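# Free independence in ultraproducts: an exact criterion and an operator norm version

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf M=\Pi_\omega M_n$ be a tracial ultraproduct, and let $\mathbf Q=B'\cap\Pi_\omega Q_n$, where $Q_n\subset M_n$ are arbitrary subalgebras and $B\subset \mathbf M$ is an arbitrary separable subalgebra. We determine exactly which separable self-adjoint spaces $X$ admit a diffuse abelian subalgebra of $\mathbf Q$ that is free independent to $X$ relative to $\mathbf Q'\cap\mathbf M$. In particular, in $R^\omega$ Popa's free independence theorem holds for the commutant of every separable subalgebra, amenable or not. We then prove the theorem in operator norm, for subfactors of finite index and for commutants of nuclear C\*-algebras, and show that neither hypothesis can be dropped. As an application, the paving size of a finite index subfactor, for arbitrary finite sets, has order $\varepsilon^{-2}$ whatever the index.

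## 0. Introduction

We strengthen Popa's free independence theorem ([P4], Theorem 0.1) in two directions. We replace its hypotheses by a necessary and sufficient condition, and we prove a version of it in operator norm.

Let $N\subset M$ be tracial von Neumann algebras and $X\subset M\ominus N$. A subalgebra $A\subset M$ is *free independent to $X$ relative to $N$* if
$$E_N(x_0a_1x_1\cdots a_rx_r)=0$$
whenever $r\ge1$, $a_i\in A\ominus\mathbb C1$, $x_1,\dots,x_{r-1}\in X$ and $x_0,x_r\in X\cup\{1\}$. Popa finds such a diffuse $A$ inside a subalgebra $\mathbf Q$ of an ultraproduct II$_1$ factor $\mathbf M$, relative to $\mathbf Q'\cap \mathbf M$, in two cases. Either $\mathbf Q=\Pi_\omega Q_n$ with $Q_n\not\prec_{M_n}Q_n'\cap M_n$, or $\mathbf Q$ is the commutant of a separable amenable algebra.

For $Q\subset M$ and $N=Q'\cap M$, let $\mathcal I(Q,N)\subset L^2M$ be the *intertwining space*: the closed span of the $Q$-$N$ subbimodules of finite right dimension. It is zero if and only if $Q\not\prec_MN$ ([P3], Theorem 2.1). Our first result says that this space is the only obstruction.

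**0.1. Theorem.** *Let $Q_n\subset M_n$ be tracial von Neumann algebras, and let $B$ be a separable von Neumann subalgebra of $\mathbf M=\Pi_\omega M_n$. Put $\mathbf Q=B'\cap\Pi_\omega Q_n$ and $\mathbf N=\mathbf Q'\cap\mathbf M$. For a separable subspace $X=X^*\subset\mathbf M\ominus\mathbf N$, the following are equivalent:*

*(i) $\mathbf Q$ contains a diffuse abelian von Neumann subalgebra that is free independent to $X$ relative to $\mathbf N$.*

*(ii) $\mathbf Q$ is of type II$_1$ and $X\perp\mathcal I(\mathbf Q,\mathbf N)$.*

**0.2. Corollary.** *$1^\circ$ Condition (i) holds for every $X$ if and only if $\mathbf Q\not\prec_{\mathbf M}\mathbf N$.*

*$2^\circ$ If the $M_n$ are McDuff II$_1$ factors, for instance if $\mathbf M=R^\omega$, then (i) holds for $\mathbf Q=B'\cap\mathbf M$, for every separable $B$ and every $X$.*

Popa's most general statement ([P4], Theorem 4.3) assumes $\mathbf Q\not\prec_{\mathbf M}\mathbf N$, and also that $\mathbf Q$ is an ultraproduct or that it is the commutant of a separable $\mathbf N$. It is therefore contained in $0.2.1^\circ$. Part $2^\circ$ applies to the central sequence algebra of any separable McDuff factor. It needs no information about the bicentralizer $\mathbf N$, which can be non-separable ([P4], 2.3), or separable and non-amenable ([Ma]).

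Theorem 0.1 also covers inclusions with $\mathcal I\neq0$, such as the ultrapower of $R\otimes1\subset(R\overline\otimes R)\rtimes\mathbb Z/2$, where the flip is an intertwiner. The closest earlier results in this direction are the one-letter criterion recalled in ([P5], 3.1) and the freeness theorem of [PV1] for elements orthogonal to the normalizer of a MASA. The irreducible case goes back to [P1], and was extended to type III factors in [HI].

For the second result, let $Q_n\subset M_n$ be finite factors with $\dim M_n\to\infty$. Write $\mathcal R\subset\mathcal M$ for their *norm* ultraproducts and $\pi:\mathcal M\to\mathbf M$ for the quotient map. Let $\mathcal D\subset\mathcal A\subset\mathcal M$ be separable unital C\*-algebras such that $\tau\circ\pi$ is faithful on $\mathcal A$, and let $E:\mathcal A\to\mathcal D$ be a trace preserving expectation. We call a standard semicircular element $t\in\mathbf M$ *free from $\mathcal A$ over $\mathcal D$* if it commutes with $\pi(\mathcal D)$ and $\{t\}''$ is free independent to $\pi(\ker E)$ relative to $\pi(\mathcal D)''$.

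**0.3. Theorem.** *Assume one of the following:*

*(a) $\sup_n[M_n:Q_n]<\infty$, and $\mathcal D$ is the norm ultraproduct of the algebras $Q_n'\cap M_n$;*

*(b) $Q_n=M_n$ for all $n$, and $\mathcal D$ is nuclear.*

*Then $\pi(\mathcal R)$ contains a standard semicircular element $t$ that is free from $\mathcal A$ over $\mathcal D$. Every such $t$ has a self-adjoint lift $s\in\mathcal R$ for which $\pi$ is isometric on $C^*(\mathcal A,s)$. Thus $s$ commutes with $\mathcal D$, and $C^*(\mathcal A,s)$ is the reduced amalgamated free product $\mathcal A*_{\mathcal D}(\mathcal D\otimes C[-2,2])$.*

The scalar case is not new. For a fixed II$_1$ factor with $Q_n=M_n$ and $\mathcal D=\mathbb C$, the existence of $s$ follows from Robert's theorem that simple monotracial C\*-algebras with strict comparison are selfless [R]. For matrix algebras and $\mathcal D=\mathbb C$, it follows from strong convergence of random matrices ([HT], [Mal]). What 0.3 adds is that $s$ can be taken in a prescribed subfactor, or with amalgamation over an arbitrary nuclear algebra. The corresponding notions of selfless inclusion and relative selflessness were introduced in [HKPR] and [GJKPR].

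**0.4. Corollary.** *Let $Q\subset M$ be II$_1$ factors, $N=Q'\cap M$, and let $u_0$ be the canonical Haar unitary of $M*_N(N\overline\otimes L\mathbb Z)$.*

*$1^\circ$ Suppose $[M:Q]<\infty$. Given $\varepsilon>0$ and finitely many noncommutative $*$-polynomials $P_i$ with coefficients in $M$, there is a unitary $u\in Q$ such that*
$$\big|\,\|P_i(u)\|-\|P_i(u_0)\|\,\big|<\varepsilon,\qquad|\tau(P_i(u))-\tau(P_i(u_0))|<\varepsilon .$$
*Conversely, if $M$ is separable, this property implies $[M:Q]<\infty$.*

*$2^\circ$ Suppose $[M:Q]<\infty$, and let $0<\varepsilon<1$ and $r=\lceil4\varepsilon^{-2}\rceil$. For every finite set $F\subset M$ there is a partition of $1$ into projections $e_1,\dots,e_r\in Q$ with*
$$\Big\|\sum_ie_ixe_i-E_N(x)\Big\|\le\varepsilon\|x-E_N(x)\|,\qquad x\in F.$$
*No $r<\varepsilon^{-2}$ has this property.*

Part $1^\circ$ is a selfless form of the relative Dixmier theorem of [P2]. The lack of such a form is pointed out in [K], with group C\*-algebras in view; see [Be] for permanence of strict comparison under finite index extensions. Part $2^\circ$ improves the bound $\lceil16\varepsilon^{-2}\rceil\lceil4[M:Q]\varepsilon^{-2}\rceil$ of [P6], and answers the question asked there of whether the order $\varepsilon^{-4}$ can be lowered.

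**0.5. Corollary.** *Let $\Gamma$ be a countable group such that $C_r^*(\Gamma)$ has a trace preserving embedding into a norm ultraproduct of matrix algebras. Then $\Gamma*_H(H\times\mathbb Z)$ and $\Gamma*_H\Gamma$ have the same property, for every amenable subgroup $H\subset\Gamma$.*

Results of this type are proved in [GKMP] for subgroups that are closed in the profinite topology.

The proof of 0.1 does not use incremental patching. We form a normalized sum of independent random unitaries, each given by a long random walk on $\mathcal U(\mathbf Q)$, and expand its moments over pair partitions. The main point is a bound on a single crossing that is uniform in all the other letters of the word. Controlling crossings by one such parameter is an idea from matrix concentration ([T], [BBH]).

The proof of 0.3 follows the plan of [R]: start from a tracially free element, correct it by comparison, and conclude with the universal property of Toeplitz–Pimsner algebras, which Ozawa [O] brought to this subject. We carry out the correction inside the subfactor, and with operator-valued covariance.

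Section 1 collects preliminaries. Section 2 proves an approximate version of 0.1, and Section 3 deduces 0.1 and 0.2. Section 4 proves 0.3. Section 5 contains the applications, and an example showing that 0.3(b) fails for $\mathcal D=C_r^*(\mathbb F_2)$.

## 1. Preliminaries

**1.1. Conventions.** Subalgebras are unital, and $\omega$ is a free ultrafilter on $\mathbb N$. Separability refers to $\|\cdot\|_2$ in von Neumann algebras and to the norm in C\*-algebras. Recall that $E_{Q'\cap M}(y)$ is the element of minimal $\|\cdot\|_2$-norm in the closed convex hull of $\{wyw^*:w\in\mathcal U(Q)\}$.

The standard semicircle law is $(2\pi)^{-1}\sqrt{4-t^2}\,dt$ on $[-2,2]$. Its orthonormal polynomials are $U_0=1$, $U_1=t$, $U_{j+1}=tU_j-U_{j-1}$. By induction,
$$U_j(t)=\sum_S(-1)^{|S|}t^{\,j-2|S|},\tag{1.1.1}$$
where $S$ runs over the sets of disjoint pairs $\{a,a+1\}\subset\{1,\dots,j\}$. We fix a continuous map $\phi:[-2,2]\to\mathbb T$ carrying the semicircle law to Haar measure.

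**1.2. Diagonalization.** We use the following standard property of ultraproducts ([Ki], Lemma A.1). Take countably many unknowns in fixed balls of $\Pi_\omega Q_n$, and countably many conditions $\|P_i\|_2\le r_i$, where the $P_i$ are $*$-polynomials in the unknowns with coefficients in $\mathbf M$. If every finite set of conditions can be met up to an arbitrarily small error, then all of them can be met exactly. The same holds for unknowns in $\mathcal R$ and coefficients in $\mathcal M$, where conditions $\|P_i\|\le r_i$ are also allowed. Unknowns may be required to be self-adjoint, positive or unitary.

**1.3. The intertwining space.** Let $Q\subset M$, $N=Q'\cap M$ and $\mathcal I=\mathcal I(Q,N)$. Let $\mathrm{Tr}$ be the canonical trace on $\langle M,e_N\rangle$. The space $\mathcal I$ is spanned by the ranges of the projections $f\in Q'\cap\langle M,e_N\rangle$ with $\mathrm{Tr}(f)<\infty$. For $x\in M$ and a countably supported probability measure $\nu$ on $\mathcal U(Q)$, put
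$$\kappa_\nu(x)=\Big\|\int wxe_Nx^*w^*\,d\nu(w)\Big\|_{2,\mathrm{Tr}}^2=\iint\|E_N(x^*w_1^*w_2x)\|_2^2\,d\nu(w_1)\,d\nu(w_2).$$

**Lemma.** *$1^\circ$ $x\perp\mathcal I$ if and only if $\inf_\nu\kappa_\nu(x)=0$.*

*$2^\circ$ If $u\in\mathcal U(Q)$ and $E_N(x^*u^jx)=0$ for all $j\ne0$, then $x\perp\mathcal I$.*

*$3^\circ$ $1\perp\mathcal I$ if and only if $Q$ is of type II$_1$.*

*Proof.* $1^\circ$ Let $\xi_0$ be the projection of $\xi=xe_Nx^*$ onto the $\mathrm{Ad}\,\mathcal U(Q)$-invariant vectors of $L^2(\langle M,e_N\rangle,\mathrm{Tr})$. Then $\xi_0\geq 0$ and $\|\xi_0\|_{2,\mathrm{Tr}}^2=\inf_\nu\kappa_\nu(x)$. For $f$ as above, $\mathrm{Tr}(f\xi_0)=\mathrm{Tr}(f\xi)=\|f\hat x\|_2^2$. Hence $\xi_0=0$ implies $x\perp\mathcal I$. If $\xi_0\ne0$, then $f=1_{[\delta,\infty)}(\xi_0)$ satisfies $f\hat x\neq0$ for small $\delta>0$.

$2^\circ$ If $\nu$ is the average of the point masses at $u,\dots,u^L$, then $\kappa_\nu(x)=\|E_N(x^*x)\|_2^2/L$.

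$3^\circ$ If $Q$ is of type II$_1$, it contains the hyperfinite factor $R$, and $E_N=\tau$ on $R$. Apply $2^\circ$ to a Haar unitary of $R$. Otherwise, some nonzero central summand $Qz$ is a matrix algebra over its center, with matrix units $e_{ij}$. The center of $Q$ lies in $N$, so $\sum e_{ij}N$ is a $Q$-$N$ bimodule. Hence $z\in\mathcal I$ and $1\not\perp\mathcal I$. $\square$

**1.4. The Toeplitz model.** Let $E:\mathcal A\to\mathcal D$ be an expectation preserving a faithful trace. Consider the Hilbert $\mathcal D$-module
$$K=\bigoplus_{m\ge1}L^2(\mathcal A,E)^{\otimes_{\mathcal D}m},$$
and let $\Omega$ be the vector $\hat1$ of its first summand. The algebra $\mathcal A$ acts on the first tensor factor, and $\ell\xi=\hat1\otimes\xi$ defines an isometry commuting with $\mathcal D$. We have
$$\ell^*a\ell=E(a),\qquad\ell^*a\Omega=0,\qquad a\in\mathcal A.\tag{1.4.1}$$
By Pimsner's theorem ([Pi]; see [BO], Section 4.6), $\mathcal T=C^*(\mathcal A,\ell)$ is universal for the first relation. That is, if $\mathcal A$ acts unitally on a Hilbert space and an operator $L$ satisfies $L^*aL=E(a)$ for all $a$, then the action extends to $\mathcal T$ with $\ell\mapsto L$.

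Put $\sigma=\ell+\ell^*$ and $\mathcal S=C^*(\mathcal A,\sigma)$, and extend $E$ to $\mathcal S$ by $E(y)=\langle\Omega,y\Omega\rangle$. The algebra $\mathcal S$ is the closed span of $\mathcal A$ and the words $a_0U_{j_1}(\sigma)a_1\cdots U_{j_r}(\sigma)a_r$ with $j_i\geq1$ and $a_1,\dots,a_{r-1}\in\ker E$. Since $U_j(\sigma)=\sum_{i=0}^j\ell^i(\ell^*)^{j-i}$, such a word sends $\Omega$ to $a_0\ell^{j_1}a_1\cdots\ell^{j_r}a_r\Omega$. So $E$ vanishes on these words and $\Omega$ is cyclic for $\mathcal S$. This identifies $\mathcal S$ with the reduced amalgamated free product in 0.3 (see [S]).

If $t\in\mathbf M$ is free from $\mathcal A$ over $\mathcal D$, then $(\mathcal A,\sigma)$ and $(\pi(\mathcal A),t)$ have the same moments, and both GNS representations are faithful. Thus $\mathcal S\simeq C^*(\pi(\mathcal A),t)$, with $\sigma\mapsto t$.

**1.5. A norm estimate.** Let $y$ be a contraction and $v$ a unitary in a tracial von Neumann algebra, and let $r\ge2$. Suppose that $\tau(y_0v^{j_1}y_1\cdots v^{j_m}y_m)=0$ whenever $m\ge1$, $0<|j_i|<r$, $y_0\in\{1,y,y^*\}$ and $y_1,\dots,y_m\in\{y,y^*\}$. Then
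$$\Big\|\frac1r\sum_{j=0}^{r-1}v^jyv^{-j}\Big\|\le\frac{2\sqrt{r-1}}r .$$
Indeed, the elements $v^jyv^{-j}$ form an $L$-free set of contractions, so ([PV2], Corollary 3.5) applies; see also ([P6], Lemma 1.1).

## 2. Approximate free independence from random walks

**2.1. Notation.** In this section $Q\subset M$ is any tracial inclusion, $N=Q'\cap M$ and $E=E_N$. We fix a countable set of contractions $X_0=X_0^*\subset M\ominus N$ such that $X_0\cup\{1\}\perp\mathcal I(Q,N)$. A *word* is an expression
$$W(t)=x_0U_{j_1}(t)x_1\cdots U_{j_r}(t)x_r,$$
with $r\geq1$, $j_i\ge1$, $x_1,\dots,x_{r-1}\in X_0$ and $x_0,x_r\in X_0\cup\{1\}$. There are countably many words.

Choose a countable subgroup $G\subset\mathcal U(Q)$ with the following two properties.

- For $x\in X_0\cup\{1\}$, the infimum of $\kappa_\nu(x)$ over measures $\nu$ on $G$ is zero.
- $E(y)$ lies in the closed convex hull of $\{gyg^*:g\in G\}$ whenever $y\in X_0$, or $y=x^*vx$ with $x\in X_0\cup\{1\}$ and $v\in G$.

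The first property needs only countably many unitaries, by Lemma 1.3. The second is then obtained by enlarging the group countably many times.

Let $\mu$ be the convolution square of a symmetric probability measure with support $G$, and put $\mu_k=\mu^{*k}$. In any unitary representation of $G$, the measure $\mu$ acts as a positive contraction, whose powers decrease to the projection onto the invariant vectors. Put $\Phi_k(y)=\int gyg^*\,d\mu_k(g)$. Then:
$$\|\Phi_k(y)-E(y)\|_2\to0\quad\text{for the elements }y\text{ listed above},\tag{2.1.1}$$
$$\int\|E(x^*vx)\|_2^2\,d\mu_{2k}(v)=\kappa_{\mu_k}(x)\to0\quad\text{for }x\in X_0\cup\{1\},\tag{2.1.2}$$
$$\|E(y)\|_2^2\le\langle\Phi_k(y),y\rangle\quad\text{for all }y\in M.\tag{2.1.3}$$

**2.2. Lemma.** *For $x\in X_0\cup\{1\}$, let*
$$\delta_k(x)=\sup_{a,b}\Big|\iint\tau\big(gxh\,a(g)\,b(h)\big)\,d\mu_k(g)\,d\mu_k(h)\Big|,$$
*where $a,b$ range over all maps from $G$ to the unit ball of $M$. Then $\delta_k(x)\to0$.*

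*Proof.* Put $c(k,l)=\int\|\Phi_l(x^*vx)\|_2^2\,d\mu_{2k}(v)$ and $Y(h)=\int gxh\,a(g)\,d\mu_k(g)$. By Cauchy–Schwarz, the squared modulus of the double integral is at most
$$\int\|Y(h)\|_2^2\,d\mu_k(h)=\iint\tau\big(a(g')^*\,\Phi_k(x^*g'^*gx)\,a(g)\big)\,d\mu_k(g)\,d\mu_k(g')\le c(k,k)^{1/2}.$$
Here we used that $\mu_k$ is symmetric and that $g'^*g$ has law $\mu_{2k}$.

Clearly $c(k,l)$ is nonincreasing in $l$. Since $\|\Phi_l(y)\|_2^2=\langle\Phi_{2l}(y),y\rangle$, the trace property gives
$$c(k,l)=\iint\tau(x^*v^*x\,w\,x^*vx\,w^*)\,d\mu_{2k}(v)\,d\mu_{2l}(w)=\int\|\Phi_k(xwx^*)\|_2^2\,d\mu_{2l}(w).$$
So $c(k,l)$ is also nonincreasing in $k$. For each fixed $m$, (2.1.1) and dominated convergence now yield
$$\limsup_kc(k,k)\le\lim_lc(m,l)=\kappa_{\mu_m}(x).$$
The right side tends to $0$ by (2.1.2). $\square$

**2.3. Proposition.** *There are self-adjoint elements $s_m\in Q$ with $\|s_m\|\le2$ such that $\|E(W(s_m))\|_2\to0$ for every word $W$.*

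*Proof.* Fix $k$. Let $g_i\in G$ have law $\mu_k$, let $z_i\in\mathbb T$ be uniform, and take all these variables independent. Define a random self-adjoint element of $Q$ by
$$s=s_{k,n}=\frac1{\sqrt{2n}}\sum_{i=1}^n(z_ig_i+\bar z_ig_i^*).$$

*The limit $n\to\infty$.* Expand the expectation of a product containing $d$ factors $s$, separated by fixed elements of $M$. A term in which some index $i$ occurs exactly once vanishes. The other terms in which some index occurs more than twice contribute $O(n^{-1/2})$. So the limit is a sum over the pair partitions of the $d$ positions. Integrating the phases and using the symmetry of $\mu_k$, each pair is filled with $g$ at its left position and $g^*$ at its right position. Different pairs carry independent variables $g$ of law $\mu_k$.

Fix a word $W$ and put $J=j_1+\dots+j_r$. By (2.1.3),
$$\mathbb E\|E(W(s))\|_2^2\le\mathbb E\int\tau\big(gW(s)^*g^*W(s)\big)\,d\mu_k(g).\tag1$$
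Assign $2J+2$ positions to the product on the right. Positions $1$ and $J+2$ are occupied by $g$ and $g^*$. Each factor $U_j(s)$ receives a *block* of $j$ consecutive positions. Call a pair $\{a,a+1\}$ *short* if it lies inside a block.

For a pair partition $\rho$ containing $\{1,J+2\}$, put
$$T_k(\rho)=\mathbb E\,\tau(\gamma_1y_1\gamma_2y_2\cdots\gamma_{2J+2}y_{2J+2}).$$
Here the $\gamma_a$ are filled in according to $\rho$, as above, and $y_a\in X_0\cup\{1\}$ is the letter following position $a$. In particular, $y_a=1$ when $a$ and $a+1$ lie in the same block, and $y_a\in X_0$ when they lie in two different blocks.

Expand every $U_j$ by (1.1.1). Inserting a short pair does not change the value of a term, because $gg^*=1$. Therefore, as $n\to\infty$, the right side of (1) converges to $\sum_\rho\sum_S(-1)^{|S|}T_k(\rho)$, where $S$ runs over the sets of short pairs of $\rho$. The inner sum vanishes unless $\rho$ has no short pair. Hence
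$$\limsup_n\mathbb E\|E(W(s_{k,n}))\|_2^2\le\sum_{\rho\text{ without short pairs}}|T_k(\rho)|.\tag2$$

*The limit $k\to\infty$.* Given such a $\rho$, choose a pair $\{a<b\}\in\rho$ with $b-a$ minimal.

Suppose $b=a+1$. This pair is not $\{1,J+2\}$, since $J\geq1$, and it is not short. So its points lie in different blocks and $y_a\in X_0$. Integrating its variable first gives $|T_k(\rho)|\le\|\Phi_k(y_a)\|_2$, which tends to $0$ by (2.1.1).

Suppose $b>a+1$. By minimality, the partner $c$ of $a+1$ lies outside $[a,b]$. The four points thus occur in the cyclic order $a,a+1,b,c$. Freeze the variables of all other pairs. By the trace property and the symmetry of $\mu_k$, what remains is an integral of the form
$$\iint\tau(gy_ah\,y'g^*\,y''h^*y''')\,d\mu_k(g)\,d\mu_k(h),$$
with fixed contractions $y',y'',y'''$. So $|T_k(\rho)|\le\delta_k(y_a)$, which tends to $0$ by 2.2.

Thus the right side of (2) tends to $0$. Sum (2) over any finite set of words, take $k$ and then $n$ large, and choose a realization for which the sum is at most its mean. This gives self-adjoint elements $s_m'\in Q$ with $\|E(W(s_m'))\|_2\to0$ for all $W$.

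*Truncation.* The words $W=U_j$ show that the moments of $s_m'$ converge to those of the semicircle law. Put $s_m=f(s_m')$, where $f(t)=\max(-2,\min(t,2))$. The spectral measures of $s_m'$ converge weakly to a measure on $[-2,2]$, and each moment stays bounded. Hence $\|s_m-s_m'\|_p\to0$ for all $p<\infty$. By Hölder's inequality, $\|W(s_m)-W(s_m')\|_2\to0$ for every $W$. $\square$

## 3. The criterion in ultraproducts

*Proof of 0.1.* Assume (i), and let $u$ be a Haar unitary in the abelian algebra. Then $E_{\mathbf N}(x^*u^jx)=0$ for $j\ne0$ and $x\in X\cup\{1\}$. So (ii) follows from parts $2^\circ$ and $3^\circ$ of Lemma 1.3.

Assume (ii). Let $X_0=X_0^*$ be countable and $\|\cdot\|_2$-dense in the unit ball of $X$. By Lemma 1.3, Section 2 applies to $\mathbf Q\subset\mathbf M$. The expectation $E_{\mathbf N}$ need not be computable coordinatewise, so we express its vanishing through additional unknowns.

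For each word $W$, let $C_W$ be a bound for $\|W(s)\|$ over all self-adjoint $s$ with $\|s\|\leq2$. Our unknowns in $\Pi_\omega Q_n$ are such an element $s$, and unitaries $w_{W,L,i}$ for $1\le i\le L<\infty$. We require all unknowns to commute with a countable self-adjoint generating set of $B$, and we require
$$\Big\|\frac1L\sum_{i=1}^Lw_{W,L,i}\,W(s)\,w_{W,L,i}^*\Big\|_2^2\le\frac{C_W^2}L\qquad\text{for all }W,L.\tag1$$

Finitely many of these conditions can be met approximately. First use 2.3 to choose $s\in\mathbf Q$ making the relevant $\|E_{\mathbf N}(W(s))\|_2$ small. For each $y=W(s)$, choose a finitely supported measure $\nu$ on $\mathcal U(\mathbf Q)$ such that $\bar y=\int wyw^*d\nu(w)$ is close to $E_{\mathbf N}(y)$. If $w_1,\dots,w_L$ are independent with law $\nu$, then
$$\mathbb E\Big\|\frac1L\sum_iw_iyw_i^*\Big\|_2^2\le\|\bar y\|_2^2+\frac{C_W^2}L,$$
and some realization does at least as well.

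By 1.2 there is an exact solution, and all its unknowns lie in $\mathbf Q$. Applying $E_{\mathbf N}$ to the average in (1) gives $\|E_{\mathbf N}(W(s))\|_2^2\le C_W^2/L$ for all $L$. So $E_{\mathbf N}(W(s))=0$ for every word.

In particular $s$ is semicircular, and $A=\{s\}''$ is diffuse. By Kaplansky's theorem, each element of $A\ominus\mathbb C1$ is a $\|\cdot\|_2$-limit of a bounded sequence in the span of the $U_j(s)$, $j\ge1$. Multilinearity and continuity now give (i). $\square$

*Proof of 0.2.* $1^\circ$ If $\mathcal I=0$, then (ii) holds for every $X$, by Lemma 1.3. Conversely, if (i) always holds, then $\mathcal I$ is orthogonal to $\mathbf M\ominus\mathbf N$ and to $1$. Being a right $\mathbf N$-module, it is also orthogonal to $\mathbf N$. So $\mathcal I=0$.

$2^\circ$ Let $x\in\mathbf M$. Since the $M_n$ are McDuff, $\mathbf M$ contains a copy of $R$ commuting with $B$, $x$ and $x^*$ ([P4], 1.7). Let $u\in R$ be a Haar unitary. Averaging over $\mathcal U(R)\subset\mathcal U(\mathbf Q)$ gives
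$$E_{\mathbf N}(x^*u^jx)=E_{\mathbf N}(u^jx^*x)=\tau(u^j)E_{\mathbf N}(x^*x)=0,\qquad j\ne0.$$
By Lemma 1.3, $x\perp\mathcal I$. Hence $\mathcal I=0$, and $1^\circ$ applies. $\square$

## 4. Free independence in operator norm

**4.1. Notation.** We work under the hypotheses of 0.3. Put $\mathcal J=\ker\pi$, and write $\tau$ also for $\tau\circ\pi$. By the Pimsner–Popa inequality [PP], there is $\lambda>0$ such that
$$E_{Q_n}(y)\ge\lambda y\qquad\text{for all }n\text{ and all }y\in(M_n)_+.\tag{4.1.1}$$
For matrix algebras this is elementary, and in case (b) we take $\lambda=1$.

By (4.1.1), nonzero projections of $Q_n'\cap M_n$ have trace at least $\lambda$. So the norm ultraproduct $\mathcal N_0$ of these algebras is finite dimensional, and $\dim Q_n\to\infty$. Thus $\pi(\mathcal R)$ is a II$_1$ factor with finite dimensional relative commutant $\pi(\mathcal N_0)$ (see [P4], 1.6), and $0.2.1^\circ$ applies to it. Let $E_0:\mathcal M\to\mathcal N_0$ and $E_{\mathcal R}:\mathcal M\to\mathcal R$ be the coordinatewise expectations. In case (a), $\mathcal N_0=\mathcal D$. In case (b), $E_0=\tau$.

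The element $t$ of 0.3 exists. In case (a), apply 0.2 to $\pi(\mathcal R)$. In case (b), the algebra $\pi(\mathcal D)''$ is amenable. By ([P4], 2.1 and 4.2), $\mathbf Q=\pi(\mathcal D)'\cap\mathbf M$ then has relative commutant $\mathbf N=\pi(\mathcal D)''$ and satisfies $\mathbf Q\not\prec_{\mathbf M}\mathbf N$, so 0.2 applies again. In both cases, choose a standard semicircular element in the resulting diffuse algebra.

Now fix any such $t$, and identify $C^*(\pi(\mathcal A),t)$ with $\mathcal S$ as in 1.4. Let $t_0\in\mathcal R$ be a self-adjoint lift of $t$, and put $\mathcal C_0=C^*(\mathcal A,t_0)$. The ideal $\mathcal C_0\cap\mathcal J$ measures the failure of $t_0$ to be the lift we want. The first lemma confines this ideal under an element of the subfactor. For $Q_n=M_n$ it is the $\sigma$-ideal property of [KR].

**4.2. Lemma.** *There is $h\in\mathcal J\cap\mathcal R$, with $0\le h\le1$, that commutes with $\mathcal C_0$ and satisfies $hy=y$ for all $y\in\mathcal C_0\cap\mathcal J$.*

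*Proof.* Let $(e_\alpha)$ be an approximate unit of $\mathcal J\cap\mathcal R$. For $y\in\mathcal J$ we have $E_{\mathcal R}(yy^*)\in\mathcal J\cap\mathcal R$, and (4.1.1) gives
$$\|(1-e_\alpha)y\|^2\le\lambda^{-1}\|(1-e_\alpha)E_{\mathcal R}(yy^*)(1-e_\alpha)\|\to0.$$
So $(e_\alpha)$ is an approximate unit of $\mathcal J$. By [A], its convex hull contains an approximate unit that is quasicentral in $\mathcal M$. Since $\mathcal C_0$ is separable, we conclude by 1.2, with $\|h\|_2=0$ as one of the conditions. $\square$

Fix such an $h$ and put $\mathcal C=C^*(\mathcal C_0,h)$. Then $h$ is central in $\mathcal C$ and $\pi(\mathcal C)=\mathcal S$. Let $F=E\circ\pi:\mathcal C\to\mathcal D$.

**4.3. Lemma.** *There is $w\in\mathcal R$ with $w^*yw=E_0(y)h^2$ for all $y\in\mathcal C$.*

*Proof.* Let $Y=Y^*\subset\mathcal M$ be a finite set of contractions with $E_0(Y)=0$, and let $0<\varepsilon<1$. Choose $0<\delta<1$ with $\delta|Y|\le\lambda\varepsilon^2/2$. By 0.2, there is a projection $q\in\pi(\mathcal R)$ of trace $\delta$, lying in an algebra that is free independent to $\pi(Y)$. Writing $q=\delta+(q-\delta)$, we find
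$$\tau(q\pi(y)^*q\pi(y))=\delta^2\|y\|_2^2\le\delta^2,\qquad y\in Y.$$

Represent $q$ by projections $q_n\in Q_n$, and put
$$z_n=E_{Q_n}\Big(\sum_{y\in Y}q_ny_n^*q_ny_nq_n\Big),\qquad e_n=q_n1_{[0,\lambda\varepsilon^2]}(z_n).$$
Then $e_n$ is a projection in $Q_n$. Chebyshev's inequality gives $\lim_\omega\tau(q_n-e_n)\le\delta^2|Y|/(\lambda\varepsilon^2)\le\delta/2$. By (4.1.1),
$$\|e_ny_ne_n\|^2\le\|e_ny_n^*q_ny_ne_n\|\le\lambda^{-1}\|e_nz_ne_n\|\le\varepsilon^2,\qquad y\in Y.$$

Represent $h$ by positive contractions $h_n\in Q_n$, and put $p_n=1_{[\varepsilon,1]}(h_n)$. Then $\lim_\omega\tau(p_n)=0$, while $\lim_\omega\tau(e_n)\geq\delta/2$. Since $Q_n$ is a factor, for $\omega$-almost all $n$ it contains a partial isometry $u_n$ with $u_n^*u_n=p_n$ and $u_nu_n^*\le e_n$.

The contraction $w=(u_nh_n)_n$ satisfies $\|w^*yw\|\le\varepsilon$ for $y\in Y$. As $\mathcal N_0$ commutes with $\mathcal R$, it also satisfies $\|w^*dw-dh^2\|\le\varepsilon^2\|d\|$ for $d\in\mathcal N_0$. Decompose each $y\in\mathcal C$ as $E_0(y)+(y-E_0(y))$ and apply 1.2. $\square$

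In case (b), the next step is a form of excision of nuclear maps, in the spirit of [MS].

**4.4. Lemma.** *There is $v\in\mathcal R$ with $v^*yv=F(y)h^2$ for all $y\in\mathcal C$.*

*Proof.* In case (a), $F=E_0$ on $\mathcal C$, so we take $v=w$. Assume (b). We claim that $E:\mathcal S\to\mathcal D$ is a pointwise norm limit of maps
$$\Theta(y)=\sum_{i,j}c_i^*\,\tau(b_i^*yb_j)\,c_j,\qquad b_i\in\mathcal S,\ c_i\in\mathcal D.\tag1$$

First, the pointwise norm closure of these maps is stable under addition. Given two of them, with data $(b_i,c_i)$ and $(b_j',c_j')$, use the combined list $(b_i,c_i)$, $(b_j'u^m,c_j')$, where $u=\phi(\sigma)$. By traciality, $u^m$ disappears from the two diagonal parts. The mixed terms tend to $0$ as $m\to\infty$, because the powers of a Haar unitary tend weakly to $0$.

Since $\mathcal D$ is nuclear, $E$ is a pointwise limit of compositions $\beta\circ\alpha$ of completely positive maps $\alpha:\mathcal S\to M_k(\mathbb C)$ and $\beta:M_k(\mathbb C)\to\mathcal D$. Taking a square root of the Choi matrix writes $\beta$ as a finite sum of maps $[x_{ij}]\mapsto\sum c_i^*x_{ij}c_j$. The map $\alpha$ corresponds to a positive functional on $M_k(\mathcal S)$ ([BO], Section 1.5). This algebra acts faithfully on $L^2(\mathcal S,\tau)^k$, so the functional is a weak\* limit of finite sums of vector functionals. Hence $\alpha$ is a pointwise limit of finite sums of maps $y\mapsto[\tau(b_i^*yb_j)]$. The claim follows.

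Given $\Theta$ as in (1), lift $b_j$ to $\tilde b_j\in\mathcal C$ and put $v_\Theta=\sum_j\tilde b_jwc_j$. Since $h$ commutes with $\mathcal D$, Lemma 4.3 gives
$$v_\Theta^*\,y\,v_\Theta=\Theta(\pi(y))h^2,\qquad y\in\mathcal C.$$
When $\Theta(1)$ is close to $1$, we have $\|v_\Theta\|\le2$. Now apply 1.2. $\square$

**4.5. Lemma.** *Put $s=(1-h^2)^{1/2}t_0+v+v^*$. Then $\|P(s)\|\le\|P(\sigma)\|$ for every noncommutative polynomial $P$ with coefficients in $\mathcal A$.*

*Proof.* Represent $\mathcal M$ faithfully on a Hilbert space $H$. We will enlarge $H$ so that $s$ becomes $L+L^*$, with $L^*aL=E(a)$ for $a\in\mathcal A$.

*The structure of $H$.* Put $H_*=\overline{\mathcal CvH}$ and $H_0=H_*^\perp$. Both spaces reduce $\mathcal C$. By 4.4, the formula
$$yv\eta\longmapsto\pi(y)\Omega\otimes h\eta$$
defines a unitary from $H_*$ onto $K\otimes_{\mathcal D}\overline{hH}$, under which $y\in\mathcal C$ acts as $\pi(y)\otimes1$. In particular $h=0$ on $H_*$, so $\overline{hH}=\overline{hH_0}\subset H_0$. Since $v^*v=h^2$, we obtain
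$$H=H_0\oplus(K\otimes_{\mathcal D}\overline{hH_0}),\qquad v\eta=\Omega\otimes h\eta\ \ (\eta\in H_0),\qquad v|_{H_*}=0.$$

Write $H_0=H_1\oplus H_2$, where $H_1=\ker(1-h)$ and $H_2=\overline{(1-h)H_0}$. By 4.2, the ideal $\mathcal C_0\cap\mathcal J$ vanishes on $H_2$. So $\mathcal C_0$ acts on $H_2$ through $\mathcal S$, and together with $h$ it defines a representation of $\mathcal S\otimes C[0,1]$.

*The enlargement.* A representation of a C\*-subalgebra extends to the whole algebra on a larger space ([D], 2.10.2). Hence $H_2$ lies in a space $\widetilde H_2$ carrying a unital representation of $\mathcal T\otimes C[0,1]$ that extends the one above. Put
$$\widetilde H_0=H_1\oplus\widetilde H_2,\qquad\widetilde H=\widetilde H_0\oplus(K\otimes_{\mathcal D}\widetilde H_0).$$
The algebra $\mathcal C_0$ acts on $H_1$ as before, and on the other two summands through $\mathcal S\subset\mathcal T$. The element $h$ acts as $1$ on $H_1$, as the coordinate function on $\widetilde H_2$, and as $0$ on the last summand.

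Extend $v$ by $v\eta=\Omega\otimes h\eta$ on $\widetilde H_0$ and by $0$ on the last summand. Then $v^*$ vanishes on $\widetilde H_0$, and
$$v^*(\xi\otimes\eta)=h\langle\Omega,\xi\rangle\eta .$$
These formulas show that $H$ reduces $\mathcal C_0$, $h$ and $v$, and that their restrictions to $H$ are the original operators.

*The isometry.* Let $\ell'$ be $0$ on $H_1$, and the image of $\ell\in\mathcal T$ on the other two summands. The operator $c=(1-h^2)^{1/2}$ commutes with $\ell'$ and $\mathcal C_0$, and vanishes on $H_1$. Put $L=c\ell'+v$. Then $L+L^*=ct_0+v+v^*$, which restricts to $s$ on $H$. For $a\in\mathcal A$ we have
$$(c\ell')^*a(c\ell')=(1-h^2)E(a),\qquad v^*av=h^2E(a).$$
Moreover, $v^*ac\ell'=0$. On $\widetilde H_0$ this holds because $ac\ell'$ preserves $\widetilde H_0$. On the last summand it holds because $\langle\Omega,a\ell\xi\rangle=\langle\ell^*a^*\Omega,\xi\rangle=0$, by (1.4.1). Taking adjoints disposes of the other mixed term.

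Therefore $L^*aL=E(a)$. By 1.4, there is a representation of $\mathcal T$ on $\widetilde H$, extending that of $\mathcal A$, with $\sigma\mapsto L+L^*$. Restricting to $H$ gives the inequality. $\square$

*Proof of 0.3.* The element $s$ of 4.5 is self-adjoint and lies in $\mathcal R$. Since $v^*v=h^2\in\mathcal J$, we have $\pi(h)=\pi(v)=0$, and hence $\pi(s)=t$. For every polynomial $P$ over $\mathcal A$,
$$\|P(s)\|\le\|P(\sigma)\|=\|\pi(P(s))\|\le\|P(s)\|.$$
So $\pi$ maps $C^*(\mathcal A,s)$ isometrically onto $\mathcal S$. $\square$

## 5. Applications and an example

*Proof of 0.4.* $1^\circ$ Let $[M:Q]<\infty$. Apply 0.3(a) to the constant sequence $Q\subset M$, with $\mathcal A\subset M$ generated by $N$ and the coefficients of the $P_i$. The unitary $\phi(s)$ is represented by unitaries $u_n\in Q$. The pairs $(\mathcal A,\phi(t))$ and $(\mathcal A,u_0)$ have the same moments with respect to faithful traces, so they also give the same norms. Since $\pi$ is isometric on $C^*(\mathcal A,s)$, we get
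$$\lim_\omega\|P_i(u_n)\|=\|P_i(u_0)\|,\qquad\lim_\omega\tau(P_i(u_n))=\tau(P_i(u_0)).$$

Conversely, assume the approximation property, and let $y\in M\ominus N$ be a contraction. By 1.5, $\|r^{-1}\sum_{j<r}u_0^jyu_0^{-j}\|<2/\sqrt r$. So the same inequality holds for some $u\in\mathcal U(Q)$. Thus $Q\subset M$ has the relative Dixmier property. For separable II$_1$ factors, this property is equivalent to finite index ([P2], Corollary 4.1).

$2^\circ$ We may assume that $F$ consists of elements of norm one in $M\ominus N$. Choose $v\in\mathcal U(Q)$ with $v^r=1$ and with spectral projections $f_1,\dots,f_r$ of trace $1/r$. Then $E_N(v^j)=0$ for $0<|j|<r$. Hence 1.5 applies to the unitary $u_0vu_0^*$, and gives
$$\Big\|\sum_iu_0f_iu_0^*\,x\,u_0f_iu_0^*\Big\|\le\frac{2\sqrt{r-1}}r<\varepsilon,\qquad x\in F.$$
By $1^\circ$, we can replace $u_0$ by some $u\in\mathcal U(Q)$. Take $e_i=uf_iu^*$.

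For the lower bound, choose a subfactor $Q_0\simeq M_k(\mathbb C)$ of $Q$. Let $\mathcal W\subset Q_0$ consist of the $k^2$ Weyl unitaries, and let $F=\mathcal W\setminus\{1\}$. Then $E_N(F)=0$, and averaging by conjugation over $\mathcal W$ gives $E_{Q_0'\cap M}$. For any partition $e_1,\dots,e_r$ of $1$,
$$\frac1{k^2}\sum_{g\in\mathcal W}\Big\|\sum_ie_ige_i\Big\|_2^2=\sum_i\|E_{Q_0'\cap M}(e_i)\|_2^2\ge\sum_i\tau(e_i)^2\ge\frac1r .$$
If the partition satisfies the required inequality for $F$, the left side is at most $\varepsilon^2+k^{-2}$. When $r<\varepsilon^{-2}$, this is impossible for large $k$. $\square$

*Proof of 0.5.* After amplification, we may assume that the matrix sizes tend to infinity. Apply 0.3(b) to $\mathcal A=C_r^*(\Gamma)$ and the nuclear algebra $\mathcal D=C_r^*(H)$. The elements of $\Gamma$ and the unitary $u=\phi(s)$ define a representation of $\Gamma*_H(H\times\mathbb Z)$ whose character is the canonical trace. This trace is faithful on $C^*(\mathcal A,u)$, so that algebra is the reduced group C\*-algebra. The subgroup generated by $\Gamma$ and $u\Gamma u^*$ is $\Gamma*_H\Gamma$. $\square$

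Corollary 0.4 shows that finite index is needed in 0.3(a). We end by showing that nuclearity cannot be omitted from 0.3(b), even when the tracially free element exists.

**5.1. Proposition.** *There are $\mathcal D\subset\mathcal A\subset\mathcal M$ as in the setting of 0.3, with matrix algebras $Q_n=M_n$ and $\mathcal D\simeq C_r^*(\mathbb F_2)$, such that some $t\in\mathbf M$ is free from $\mathcal A$ over $\mathcal D$, but no such $t$ has a lift $s$ with $\pi$ isometric on $C^*(\mathcal A,s)$.*

*Proof.* By [CM] and [H], applied to independent Haar unitaries, there are pairs $V_1,V_2\in U(n)$ with two properties. They converge strongly to the generators of $C_r^*(\mathbb F_2)$. Also, for large $n$, the map
$$T(x)=\tfrac14\sum_i(V_ixV_i^*+V_i^*xV_i)$$
has $\|\cdot\|_2$-operator norm at most $0.9$ on traceless matrices.

In $M_n=M_n(\mathbb C)\otimes M_n(\mathbb C)\otimes M_2(\mathbb C)$, put
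$$u_i=V_i\otimes\mathrm{diag}(-1,1,\dots,1)\otimes1 .$$
Changing the signs of both generators defines an automorphism of $C_r^*(\mathbb F_2)$. So the $u_i$ generate a copy $\mathcal D$ of this algebra in $\mathcal M$, with its canonical trace. Put $\mathcal A=\mathcal D\otimes M_2(\mathbb C)$ and $E=\mathrm{id}\otimes\mathrm{tr}$.

The element $\pi(u_i)$ is represented by $V_i\otimes1\otimes1$. By 0.2, the ultraproduct of the last two tensor factors contains a standard semicircular element free from $M_2(\mathbb C)$. This element is free from $\mathcal A$ over $\mathcal D$.

Now let $x\in\mathcal D'\cap\mathcal M$. Write its coordinates as matrices over the middle factor, with entries $x_{ab}\in M_n(\mathbb C)\otimes M_2(\mathbb C)$. The first column of any such matrix $z$ satisfies $\sum_a\|z_{a1}\|_2^2\le\|z\|^2$. Applying this to $u_ixu_i^*-x$ and $u_i^*xu_i-x$, we get, along $\omega$,
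$$\|(T-1)x_{11}\|_2\to0,\qquad\sum_{a\ne1}\|(T+1)x_{a1}\|_2^2\to0.$$
By the spectral bound on $T$, the entry $x_{11}$ approaches $1\otimes M_2(\mathbb C)$, and $\sum_{a\ne1}\|x_{a1}\|_2^2\to0$. It follows that the unital completely positive map
$$\chi(x)=\lim_\omega(\mathrm{tr}\otimes\mathrm{id})(x_{11})$$
satisfies $\chi(x^*x)=\chi(x)^*\chi(x)$. So $\chi:\mathcal D'\cap\mathcal M\to M_2(\mathbb C)$ is a $*$-homomorphism, and it is the identity on $M_2(\mathbb C)$.

Suppose that a lift $s$ as in the statement exists. Then $u=\phi(s)$ commutes with $\mathcal D$. Choose a traceless unitary $y\in M_2(\mathbb C)$ commuting with $\chi(u)$. Since $\pi$ is isometric on $C^*(\mathcal A,s)$, the estimate 1.5 gives
$$1=\Big\|\chi\Big(\frac1r\sum_{j<r}u^jyu^{-j}\Big)\Big\|\le\frac2{\sqrt r}$$
for all $r\geq2$, a contradiction. $\square$

**5.2. Remark.** Two questions remain open here. We do not know whether every non-nuclear $\mathcal D$ that embeds as in 0.3 has an embedding for which the lifting fails. We have also determined the paving size in $0.4.2^\circ$ only up to a factor of about $4$.
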